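\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem,mathtools,hyperref}
\setlist[enumerate]{label=\emph{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\parindent=0pt
\parskip=3pt
\title[Inelasticity of soliton collisions]{Inelasticity of soliton collisions for the nonlinear Klein-Gordon equation on the line}
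\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation
\[
\partial_{tt}u-\partial_{xx}u+u-u^p=0,\quad (t,x)\in\R\times\R,
\]
where $p\ge3$ is an odd integer. We prove that a pure two-soliton at $+\infty$, with any two distinct velocities, is never a pure multi-soliton at $-\infty$. For an arbitrary number of solitons and $p\ge5$, we prove that purity in both time directions forces every relative Doppler factor to be an algebraic unit. Up to a boost, this leaves at most countably many velocity configurations, and none in which two velocities are rational. For $p=3$ and any number of solitons, we obtain inelasticity for almost all velocities. No small parameter is used. The proofs combine an expansion of multi-solitons to all exponential orders with a non-archimedean argument, which shows that the tails reflected between the solitons cannot all be cancelled by nonlinear terms.
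\end{abstract}
\maketitle

\section{Introduction}
\subsection{Problem Setup}
Let $p\ge3$ be an odd integer and $\Box=\partial_{tt}-\partial_{xx}$. The focusing nonlinear Klein-Gordon equation
\begin{equation}\label{nlkg}
\Box u+u-u^p=0,\quad (t,x)\in\R\times\R,
\end{equation}
is locally well-posed for real data $\vec u=(u,\partial_tu)\in H^1\times L^2$. Set $W(u)=\frac12u^2-\frac1{p+1}u^{p+1}$. The energy density $e=\frac12(u_t^2+u_x^2)+W(u)$ and the momentum density $b=-u_tu_x$ satisfy
\begin{equation}\label{laws}
\partial_te+\partial_xb=0,\quad \partial_tb+\partial_x(e-2W)=0.
\end{equation}
The ground state is
\[
Q(\xi)=\Big(\frac{p+1}2\Big)^{\frac1{p-1}}\sech^{a}(\xi/a),\quad a=\frac2{p-1}.
\]
The Lorentz frame of rapidity $\theta\in\R$ has coordinates
\[
\tau_\theta=t\cosh\theta-x\sinh\theta,\quad \xi_\theta=x\cosh\theta-t\sinh\theta.
\]
The functions $\pm Q(\xi_\theta-x_0)$ are the solitons of \eqref{nlkg}. They have velocity $\tanh\theta$, energy $M\cosh\theta$ and momentum $M\sinh\theta$, where $M=\int (Q')^2$.

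\begin{definition}
A solution $u$ is a \emph{pure $K$-soliton at $+\infty$} if there are rapidities $\theta_1<\dots<\theta_K$, signs $\sigma_j=\pm1$ and shifts $x_j\in\R$ such that
\begin{equation}\label{pure}
\lim_{t\to+\infty}\Big\|\vec u(t)-\sum_{j=1}^K\vec Q_j(t)\Big\|_{H^1\times L^2}=0,\quad Q_j=\sigma_jQ(\xi_{\theta_j}-x_j).
\end{equation}
The definition at $-\infty$ is the same. An \emph{elastic collision} is a global solution which is a pure $K$-soliton at $+\infty$ with $K\ge2$, and a pure $K'$-soliton at $-\infty$ for some $K'$.
\end{definition}

We assume no rate of convergence, and no relation between the incoming and the outgoing parameters.

\subsection{Statement of the Main Results}
Recall that an algebraic unit is an algebraic integer whose inverse is also an algebraic integer.

\begin{theorem}\label{many}
Let $u$ be an elastic collision for \eqref{nlkg}, with outgoing rapidities $\theta_1<\dots<\theta_K$.
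\begin{enumerate}
\item If $p\ge5$, then $e^{\theta_i-\theta_j}$ is an algebraic unit for all $i,j$.
\item If $p=3$, then each of the $K-1$ numbers $e^{\theta_{j+1}-\theta_j}$ is algebraic over the field generated by the other ones.
\end{enumerate}
\end{theorem}

Thus, for every odd $p$ and every $K$, almost no velocity vector admits an elastic collision, whatever the signs and positions. For $p\ge5$ the exceptional velocity vectors form, up to a boost, an at most countable set. Moreover $e^{2(\theta_i-\theta_j)}=\frac{1+v}{1-v}$, where $v$ is the relative velocity, and $1$ is the only positive rational unit. So for $p\ge5$, \emph{one pair of solitons with rational relative velocity makes the whole collision inelastic}.

For two solitons there is no exception.

\begin{theorem}\label{two}
For every odd $p\ge3$, equation \eqref{nlkg} has no elastic collision with $K=2$.
\end{theorem}

\begin{remark}
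Pure multi-solitons in one time direction were constructed for the Klein-Gordon equation by C\^ote and Mu\~noz \cite{CM}, and with excited states by C\^ote and Martel \cite{CoMa}. Friederich \cite{F} classified them assuming an algebraic rate of convergence, and Chen and Jendrej \cite{CJ} did so without a rate in dimension three. Aryan \cite{A} constructed two-solitary waves at logarithmic distance. As recalled in \cite{A}, nonintegrable equations are expected to have no multi-soliton which is pure in both time directions.

This expectation has been confirmed for few models. For the quartic Korteweg-de Vries equation, Martel and Merle treated two perturbative regimes \cite{MM1,MM2}, and then an explicit range of speeds, for two or more solitons \cite{MM3}. Liu and Yang \cite{LY} recently reached all speeds for two solitons. Mu\~noz \cite{Mu} considered general nonlinearities, and Martel and Merle \cite{MM5} the critical wave equation in dimension five. We know of no earlier published inelasticity theorem for \eqref{nlkg}.
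\end{remark}

\begin{remark}
The idea of detecting inelasticity in the far tail of the solution comes from \cite{MM3}, and a Laplace transform is used for this purpose in \cite{LY}. The link between elasticity and reflectionless linearized operators is familiar in physics, see \cite{KHO}. The proofs in \cite{MM3,LY} isolate a leading interaction term. Here no fixed order is enough, for the following reason.

The tail of a soliton is reflected by its neighbour, and then travels back and forth. Purity at $-\infty$ allows only finitely many such waves to leave the train of solitons. However, a reflected wave may be cancelled by nonlinear terms of arbitrarily high order, which we cannot compute. We therefore measure decay rates with a non-archimedean absolute value. Nonlinear terms add decay rates, so they never increase this size. Each passage between two solitons, on the other hand, brings in a Doppler factor.
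\end{remark}

\begin{remark}
For $K\ge3$, we do not know whether the exceptional velocities in Theorem \ref{many} can be removed. Equal velocities, which include the logarithmic regime of \cite{A}, are not covered. The assumption on $p$ makes the nonlinearity $|u|^{p-1}u$ a polynomial, and this is essential in Sections \ref{s:exp} and \ref{s:past}.
\end{remark}

\subsection{Notation}
We write $X=(t,x)$, $\tau_j=\tau_{\theta_j}$, $\xi_j=\xi_{\theta_j}$, $v_j=\tanh\theta_j$, $\gamma_j=\cosh\theta_j$, and
\[
R=\sum_jQ_j,\quad V_j=pQ_j^{p-1},\quad \cL_j=-\partial_{\xi_j}^2+1-V_j.
\]
The letters $c,\delta$ and $C$ denote small and large positive constants. We often use
\begin{equation}\label{frame}
\xi_\alpha=\sinh(\theta-\alpha)\,\tau_\theta+\cosh(\theta-\alpha)\,\xi_\theta.
\end{equation}
A locally bounded function of $\xi\in\R$ is \emph{tame} if, at each end $\xi\to\pm\infty$ and for every $N$, it is a finite linear combination of functions $\xi^ne^{\mu\xi}$, $\mu\in\R$, up to $O(e^{-N|\xi|})$. We say that $e^{\mu\xi}$ \emph{occurs} at an end if its polynomial coefficient is not zero.

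\subsection{Ground state and spectral theory}
The operator $\cL=-\partial_\xi^2+1-pQ^{p-1}$ has a single negative eigenvalue $-\nu^2$, where
\[
\nu^2=\tfrac14(p+1)^2-1\ge3.
\]
The eigenfunction is $Y=Q^{(p+1)/2}$, and $\cL\ge0$ on $Y^\perp$. For $\lambda>0$ and $\kappa=\sqrt{1+\lambda^2}$, let $\varphi_\lambda$ be the solution of
\begin{equation}\label{hom}
(\cL+\lambda^2)\varphi=0
\end{equation}
such that $\varphi_\lambda\sim e^{-\kappa\xi}$ at $+\infty$. By Sturm theory $\varphi_\lambda>0$ if $\lambda\ge\nu$, and $\varphi_\nu$ is a multiple of $Y$. At each end, a nonzero solution of \eqref{hom} is equivalent to a nonzero multiple of $e^{\kappa\xi}$ or of $e^{-\kappa\xi}$.

\begin{lemma}\label{ode}
\begin{enumerate}
\item Let $V=0$ or $V=pQ^{p-1}$. If $g$ is tame and $-\varphi''+(\kappa^2-V)\varphi=g$, then $\varphi$ and $\varphi'$ are tame, and the expansions solve the equation formally.
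\item Let $p\ge5$ and $2\kappa\notin\Z$. For any nonzero solution of \eqref{hom}, there is an end at which both $e^{\kappa\xi}$ and $e^{-\kappa\xi}$ occur.
\item Let $p=3$ and $T=\tanh\xi$. For $\kappa=\pm\sqrt{1+\lambda^2}$, the function
\[
\psi_\kappa=e^{-\kappa\xi}(3T^2+3\kappa T+\kappa^2-1)
\]
solves \eqref{hom}. If $\kappa_i^2=1+\lambda_i^2$, $\lambda_3=\lambda_1+\lambda_2$ and $\omega=\kappa_1+\kappa_2+\kappa_3$, then there is a polynomial $\Pi$ such that
\begin{equation}\label{vertex}
\psi_{\kappa_1}\psi_{\kappa_2}\psi_{\kappa_3}\sech\xi=(\lambda_1\lambda_2\lambda_3)^2e^{-\omega\xi}\sech\xi+\partial_\xi\big(\Pi(T)e^{-\omega\xi}\sech\xi\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (i). For $V=0$ this is the variation of constants formula. In general $\varphi$ is exponentially bounded, and we iterate the first case, using that $V$ is tame and $O(e^{-2|\xi|})$.

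Proof of (ii). With $y=\xi/a$, $s=1+a$ and $m=\pm a\kappa$, equation \eqref{hom} becomes
\begin{equation}\label{PT}
\varphi_{yy}=\big(m^2-s(s+1)\sech^2y\big)\varphi.
\end{equation}
None of $s$, $m$, $m\pm s$ is an integer. The two functions
\[
e^{-my}\,{}_2F_1\big(-s,1+s;1+m;(1+e^{2y})^{-1}\big)
\]
form a basis of solutions. Up to a factor, they are the only solutions in which just one of $e^{\pm my}$ occurs at $+\infty$. By Gauss's connection formula, their coefficients of $e^{-my}$ and $e^{my}$ at $-\infty$ are
\[
\frac{\Gamma(1+m)\Gamma(m)}{\Gamma(1+m+s)\Gamma(m-s)}\quad\text{and}\quad\frac{\Gamma(1+m)\Gamma(-m)}{\Gamma(-s)\Gamma(1+s)}.
\]
Neither vanishes.

Proof of (iii). The first claim is a direct computation. The derivative of $T^ne^{-\omega\xi}\sech\xi$ is $e^{-\omega\xi}\sech\xi$ times a polynomial in $T$ of degree $n+1$. So \eqref{vertex} holds with some constant in place of $(\lambda_1\lambda_2\lambda_3)^2$, and we find this constant by taking residues at $i\pi/2$. With $\xi=i\pi/2+w$ and $z=\lambda^2-1$, equation \eqref{hom} gives
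\[
e^{i\pi\kappa/2}\psi_\kappa=\frac3{w^2}\Big(1-\frac z6w^2+\Big(\frac{z^2}{24}-\frac1{10}\Big)w^4+g_5w^5+\Big(\frac{z^3}{144}-\frac z{36}-\frac2{189}\Big)w^6+\cdots\Big).
\]
The constant is $27$ times the coefficient of $w^6$ in the product of $w/\sinh w$ and three such series, so $g_5$ plays no role. With $s_i=\lambda_i^2$, it equals
\[
s_1s_2s_3+\tfrac3{16}(s_1+s_2+s_3-2)\big(s_1^2+s_2^2+s_3^2-2s_1s_2-2s_1s_3-2s_2s_3\big).
\]
The last factor vanishes when $\lambda_3=\lambda_1+\lambda_2$.
\end{proof}

Recall also that
\begin{equation}\label{sech}
\int e^{-\omega\xi}\sech\xi\,d\xi=\frac\pi{\cos(\pi\omega/2)},\quad |\omega|<1.
\end{equation}
By analytic continuation, for any $\omega\notin2\Z+1$, the right side is the difference between the constant terms at $+\infty$ and $-\infty$ of a primitive of the integrand.

\subsection{Outline of the paper}
Section \ref{s:rate} shows that the convergence in \eqref{pure} is exponential. Section \ref{s:exp} expands $u$ to all orders in the future light cone. Section \ref{s:past} derives the restriction that purity at $-\infty$ places on this expansion. Theorems \ref{many} and \ref{two} are proved in Sections \ref{s:many} and \ref{s:two}.

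\section{Exponential Convergence}\label{s:rate}

\begin{proposition}\label{rate}
If \eqref{pure} holds, then $\|\vec u(t)-\vec R(t)\|_{H^1\times L^2}\lesssim e^{-\delta t}$ for some $\delta>0$.
\end{proposition}

\subsection{Decomposition around the solitons}
Let $|v|<1$, $\gamma=(1-v^2)^{-1/2}$, $Q_v=Q(\gamma\,\cdot)$ and $\vec Q_v=(Q_v,-vQ_v')$. We use the following facts from \cite[Section 2]{CM}. The adjoint of the linearized flow in the moving frame has exponentially decaying eigenfunctions $\vec Z^\pm_v$, with eigenvalues $\pm\nu/\gamma$. They are orthogonal to $\partial_x\vec Q_v$, and for $\vec\varepsilon=(\varepsilon,\eta)\in H^1\times L^2$,
\begin{multline}\label{coer}
\int\big(\varepsilon_x^2+\varepsilon^2-pQ_v^{p-1}\varepsilon^2+\eta^2+2v\varepsilon_x\eta\big)\\
\ge c\|\vec\varepsilon\|_{H^1\times L^2}^2-C\langle\vec\varepsilon,\partial_x\vec Q_v\rangle^2-C\sum_\pm\langle\vec\varepsilon,\vec Z^\pm_v\rangle^2.
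\end{multline}
By modulation \cite[Section 3]{CM}, for $t\ge T_0$ large we write $\vec u=\sum_j\vec Q_j(t,\cdot-y_j(t))+\vec\varepsilon$, with $\vec\varepsilon$ orthogonal to each $\partial_x\vec Q_j(t,\cdot-y_j)$. Then $y_j\to0$ and $n(t):=\|\vec\varepsilon\|^2_{H^1\times L^2}\to0$. Let $\alpha_j^\pm$ be the scalar product of $\vec\varepsilon$ with $\vec Z^\pm_{v_j}$ centered on the $j$-th soliton. The equation of $\vec\varepsilon$ gives
\begin{equation}\label{mod}
|\dot y_j|\lesssim n^{1/2}+e^{-ct},\quad |\dot\alpha_j^\pm\mp\nu\gamma_j^{-1}\alpha_j^\pm|\lesssim n+e^{-ct}.
\end{equation}
We integrate $\alpha_j^+$ from $+\infty$ and $\alpha_j^-$ from $T_0$. For $A=\sum_{j,\pm}(\alpha_j^\pm)^2$, this yields
\begin{equation}\label{Aest}
A(t)\lesssim\int_{T_0}^\infty e^{-c|t-s|}n(s)^2\,ds+e^{-ct}.
\end{equation}

Let $\sqrt t\le\ell\le c_0t$ with $c_0$ small, and $I_j=[v_jt-\ell,v_jt+\ell]$. Denoting by $\|\cdot\|_I$ the energy norm on $I$, we have
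\begin{equation}\label{loc}
c\|\vec\varepsilon\|_{I_j}^2-CA-Ce^{-c\ell}\le\int_{I_j}(e-v_jb)-\frac M{\gamma_j}\le Cn+Ce^{-c\ell}.
\end{equation}
Indeed, the soliton is a critical point of $\int(e-v_jb)$, so the terms of order $0$ and $1$ in $\vec\varepsilon$ give $M/\gamma_j+O(e^{-c\ell})$. The terms of order at least $3$ are $o(\|\vec\varepsilon\|_{I_j}^2)$. In the quadratic term we insert $\vartheta^2+(1-\vartheta^2)$, where $\vartheta$ is a cutoff around the soliton at a large fixed scale. We apply \eqref{coer} to $\vartheta\vec\varepsilon$, and the rest is pointwise coercive.

Outside $\bigcup I_j$, the function $u$ is uniformly small. Hence, in this region,
\begin{equation}\label{vac}
W(u)\ge0,\qquad e-vb\simeq u^2+u_x^2+u_t^2\quad\text{for }|v|\le\max_j|v_j|.
\end{equation}

\subsection{Proof of Proposition \ref{rate}}
\textbf{Step 1.} We claim that $n$ is integrable. For $\delta$ small, let $\zeta$ be smooth, even and nonincreasing on $\R_+$, with $\zeta=1$ on $[0,\delta^2]$, $\zeta=0$ on $[\delta,\infty)$ and $|z\zeta'(z)|\le2/|\log\delta|$. Set $\zeta_j=\zeta(x/t-v_j)$ and
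\[
F(t)=\sum_j\gamma_j^2v_j\int(x-v_jt)\,\zeta_j\,e\,dx.
\]
Since $y_j$ is bounded, $|F|\le C(1+\delta tn)$, with $C$ independent of $\delta$. By \eqref{laws},
\[
F'=\sum_j\gamma_j^2v_j\int\zeta_j(b-v_je)+O\big(n/|\log\delta|+e^{-c_\delta t}\big).
\]
We have $\gamma_j^2v_j(b-v_je)=e-\gamma_j^2(e-v_jb)$ and $\int e=M\sum\gamma_j$. So the sum equals
\[
-\int\Big(1-\sum_j\zeta_j\Big)e-\sum_j\gamma_j^2\Big(\int\zeta_j(e-v_jb)-\frac M{\gamma_j}\Big).
\]
Write $\zeta$ as an average of indicator functions of intervals. For $\delta$ small and $t$ large, \eqref{loc} and \eqref{vac} give $F'\le-cn+CA+Ce^{-c_\delta t}$. By \eqref{Aest} and $n\to0$, the function $I(t)=\int_{T_0}^tn$ then satisfies $I\le C_\delta+C\delta tI'$. Fix $\delta$ with $C\delta\le\frac12$. If $I$ exceeded $C_\delta$, it would grow at least like $t^2$, which is impossible since $n$ is bounded.

\textbf{Step 2.} We claim that $n$ decays faster than any power of $t$. We use a functional of the type introduced in \cite{MM4}, see also \cite{CoMa,F}. Let $\chi(t,x)$ be continuous, equal to $v_j$ on $I_j$, affine between these intervals and constant on the two outer half-lines. Set
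\[
H=\int(e-\chi b)-\sum_j\frac M{\gamma_j},\qquad cn-CA-Ce^{-c\ell}\le H\le Cn+Ce^{-c\ell}.
\]
By \eqref{laws},
\begin{equation}\label{Hdot}
H'=-\int\chi_x(e-\chi b-2W)-\int(\chi_t+\chi\chi_x)b.
\end{equation}
Take $\ell=\sqrt t$. Between the intervals $I_j$, both $\chi_x-1/t$ and $\chi_t+\chi\chi_x$ are $O(t^{-3/2})$. From \eqref{loc} and \eqref{vac} we obtain
\[
(tH)'\ge-C\big(A+t^{-1/2}n+e^{-c\sqrt t}\big).
\]
By Step 1, $\liminf tn=0$. Integrating to infinity,
\begin{equation}\label{nest}
n(t)\lesssim A(t)+\frac1t\int_t^\infty\big(A+s^{-1/2}n\big)\,ds+e^{-c\sqrt t}.
\end{equation}
In particular $n\lesssim A+1/t$. For $w=\min(t,S)$, estimate \eqref{Aest} gives $\sup wn\lesssim1+\sup wn^2$, uniformly in $S$. Since $n\to0$, it follows that $n\lesssim1/t$. Finally, if $n\lesssim t^{-k}$ with $k\ge1$, then $A\lesssim t^{-2k}$, and \eqref{nest} gives $n\lesssim t^{-k-1/2}$.

\textbf{Step 3.} Take now $\ell=c_0t$. Then \eqref{Hdot} gives $|H'|\lesssim n/t+e^{-ct}$, so $(t^CH)'\gtrsim-t^C(A+e^{-ct})$ for some $C$. By Step 2,
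\[
n(t)\lesssim A(t)+\int_t^\infty s^CA(s)\,ds+e^{-ct}.
\]
Let $\bar n(t)=\sup_{s\ge t}n(s)$. By \eqref{Aest}, $A(s)\lesssim\bar n(3s/4)^2+e^{-cs}$. Using Step 2 again,
\[
\bar n(t)\le C\bar n(3t/4)^{3/2}+Ce^{-ct}.
\]
Fix $\eta$ with $C\eta^{1/2}\le\frac12$, and then $T_1$ large. The bound $\bar n\le\eta e^{-t/T_1}$ holds on $[T_1,4T_1/3]$, and it propagates to all later times because $\frac34\cdot\frac32>1$. Integrating the estimate on $\dot y_j$ in \eqref{mod} ends the proof.\qed

\section{Expansion to All Orders}\label{s:exp}
From now on $u$ is an elastic collision. In this section we work in $\cC=\{t\ge1,\ |x|\le t\}$. The lines $\xi_j=0$ cut the cone $\{|x|\le t\}$ into closed sectors
\[
S_0=\{\xi_1\le0\},\quad S_j=\{\xi_{j+1}\le0\le\xi_j\},\quad S_K=\{\xi_K\ge0\}.
\]
Let $\rho=\min_j\tau_j\simeq t$ and $\Gamma_j=\cC\cap\{\rho=\tau_j\}$. By homogeneity and compactness,
\begin{equation}\label{gain}
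|\xi_j|\ge c\rho\ \text{ on }\cC\setminus\Gamma_j,\qquad N\tau_i+|\xi_j|\ge(N+c)\rho\ \text{ on }\cC\text{ for }i\ne j.
\end{equation}
Here and below, a gain $c>0$ in an exponent $N+c$ is uniform for $N$ in compact subsets of $(0,\infty)$.

A linear form $k$ on $\R^2$ can be written $k=\lambda\tau_j+\mu\xi_j$. We call $\lambda=\lambda_j(k)$ its \emph{frequency at $j$}.

\subsection{An algebra of functions}
Let $\cA$ be the set of bounded functions $w$ on $\cC$ which, for every $N$, can be written off the lines $\xi_j=0$ as
\begin{equation}\label{rep}
w=\sum_{j=0}^K\one_{S_j}\sum_kP_{j,k}e^{-k}+\sum_{j=1}^K\sum_{\lambda,n}\tau_j^ne^{-\lambda\tau_j}g_{j,\lambda,n}(\xi_j)+O(e^{-Nt}).
\end{equation}
Here the sums are finite and the $P_{j,k}$ are polynomials in $X$. The $k$ are linear forms with $k\ge0$ on $S_j$. Moreover $\lambda\ge0$ and $|g_{j,\lambda,n}(\xi)|\lesssim e^{-N|\xi|}$. We speak of \emph{sector terms} and \emph{core terms}. The subset $\cA_+$ is defined by requiring $\lambda>0$, and $k>0$ on $S_j\setminus\{0\}$.

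Let $G$ be the Green operator of $\Box+1$ which integrates over the future,
\[
Gg(X)=\frac12\int_{|x'|\le t'}J_0\big(\sqrt{t'^2-x'^2}\big)\,g(X+X')\,dX'.
\]
Since $|J_0|\le1$, it preserves the bound $O(e^{-k})$ for any linear form $k$ which is positive on both future null rays. Hence it preserves $O(e^{-N\rho})$, because $e^{-N\rho}\simeq\sum_je^{-N\tau_j}$. If $g$ decays exponentially, $Gg$ is the only exponentially decaying solution of $(\Box+1)w=g$ in $\cC$. Indeed, the energy on $\{|x|\le t\}$ of a mollified free solution is nondecreasing.

\begin{lemma}\label{algebra}
\begin{enumerate}
\item $\cA$ is an algebra and $\cA_+$ is an ideal of it. Moreover $Q_j\in\cA$, and $Q_iQ_j\in\cA_+$ for $i\ne j$.
\item $G\cA_+\subset\cA_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (i). We multiply two representations of order $N$ and obtain one of order $cN$. A core term at $j$ is $O(e^{-cNt})$ wherever $|\xi_j|\gtrsim t$. So the only product to discuss is that of a core term at $j$ with a sector term in an adjacent sector. There we write $k=\lambda\tau_j+\mu|\xi_j|$, and $k\ge0$ gives $\mu\ge-C_0\lambda$. If $\lambda\le N/(2C_0)$, the product is a core term of order $N/3$, up to $O(e^{-cNt})$. Otherwise $k+N|\xi_j|\ge cNt$ on both edges of the sector, so the product is $O(e^{-cNt})$. Exponents and frequencies add, which proves the remaining claims.

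Proof of (ii). Let $0<j<K$. A form which is positive on $S_j\setminus\{0\}$ is positive on one of the two null rays. Hence it is positive on one of the half-cones $\{\xi_j\ge0\}$, $\{\xi_{j+1}\le0\}$. Accordingly we write $\one_{S_j}$ as $\one_{\xi_j>0}-\one_{\xi_{j+1}>0}$ or as $\one_{\xi_{j+1}<0}-\one_{\xi_j<0}$. Every term of \eqref{rep} thus becomes a sum of terms $\tau_j^ne^{-\lambda\tau_j}g(\xi_j)$ with $\lambda>0$, where
\[
g=\one_{\pm\xi>0}\,\xi^me^{-\mu|\xi|}\ \text{ with }\mu>-\lambda,\qquad\text{or}\qquad g=O(e^{-N|\xi|}).
\]
We solve $((\partial_\tau-\lambda)^2-\partial_\xi^2+1)\varphi=\tau^ng$ by descending induction on the power of $\tau$, using the kernel $e^{-\kappa|\xi|}/(2\kappa)$, where $\kappa=\sqrt{1+\lambda^2}>\lambda$. On each half-line, the coefficients of $\varphi$ are exponential polynomials with decay rates $\mu$ and $\kappa$, up to $O(e^{-N|\xi|/2})$. So $e^{-\lambda\tau_j}\varphi$ has the required form with order $N/2$. It decays exponentially in $\cC$, and is therefore the image of our term under $G$.
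\end{proof}

For $w\in\cA$, fix $\xi_j=\xi\ne0$ and let $\tau_j=\tau\to\infty$. Then \eqref{rep} gives a unique expansion
\begin{equation}\label{site}
w\sim\sum_\lambda e^{-\lambda\tau}w_{j,\lambda}(\tau,\xi)
\end{equation}
over a locally finite subset of $[0,\infty)$. For $N$ large, $e^{-\lambda\tau}w_{j,\lambda}$ is the sum of the terms of frequency $\lambda$ among the core terms at $j$ and the sector terms in $S_{j-1}$ and $S_j$. So $w_{j,\lambda}$ is a polynomial in $\tau$ with tame coefficients. Its expansions at $-\infty$ and $+\infty$ determine $P_{j-1,k}$ and $P_{j,k}$. In particular, for each $k$, these polynomials do not depend on the representation once $N$ is large.

\subsection{Expansion of the solution}
Set $\cH=\Box+1-\sum_jV_j$ and $Y_j=e^{-\nu\tau_j}Y(\xi_j-x_j)\in\cA_+$.

\begin{lemma}\label{linear}
Let $r=O(e^{-N\rho})$ and $\cH r=O(e^{-(N+c)\rho})$ in $\cC$. Then
\[
r=\sum_j\alpha_jY_j+O(e^{-(N+c')\rho})
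\]
for some constants $\alpha_j$, which vanish if $\nu<N$.
\end{lemma}

\begin{proof}
Define $r_j=G(\one_{\Gamma_j}V_jr)$ on the whole plane. With $\eta=\min(1,N/2)$, the two forms $N\tau_j\pm\eta\xi_j$ are positive on the null rays, so $|r_j|\lesssim e^{-N\tau_j-\eta|\xi_j|}$. By \eqref{gain}, $r=\sum r_j+O(e^{-(N+c')\rho})$ in $\cC$. For $\tau_j$ large we have $|\xi_j|\gtrsim\tau_j$ outside $\Gamma_j$. So \eqref{gain} also gives
\[
(\partial_{\tau_j}^2+\cL_j)r_j=\one_{\Gamma_j}V_j(r-r_j)-\one_{\R^2\setminus\Gamma_j}V_jr_j=O\big(e^{-(N+c')\tau_j-|\xi_j|}\big).
\]
We view this as an equation in $L^2(d\xi_j)$. The component of $r_j$ along the negative eigenfunction solves a scalar ODE, and equals $\alpha_jY_j+O(e^{-(N+c'/2)\tau_j})$. On the orthogonal complement $\cL_j\ge0$, so no nonzero homogeneous solution tends to $0$ in $L^2$. This component is therefore given by Duhamel's formula from $+\infty$. The propagator $\sin(s\sqrt{\cL_j})/\sqrt{\cL_j}$ has norm $O(1+s)$ from $L^2$ to $H^1\subset L^\infty$, and the lemma follows.
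\end{proof}

\begin{proposition}\label{expand}
We have $u-R\in\cA_+$.
\end{proposition}

\begin{proof}
Let $\cE(U)=(\Box+1)U-U^p$. It suffices to find, for arbitrarily large $N$, a function $U\in R+\cA_+$ such that
\begin{equation}\label{induct}
\cE(U)\in\cA_+,\qquad |u-U|+|\cE(U)|\lesssim e^{-N\rho}.
\end{equation}
By Proposition \ref{rate}, we can fix $\delta>0$ such that $u-R$ and the products $Q_iQ_j$, $i\ne j$, are $O(e^{-2\delta\rho})$. Then $U=R$ satisfies \eqref{induct} with $N=2\delta$. We show that any $N\ge2\delta$ can be improved to $N+c$. Note that for $U=R+O(e^{-\delta\rho})$ and $w=O(e^{-N'\rho})$ with $N'\ge\delta$,
\begin{equation}\label{taylor}
\cE(U+w)=\cE(U)+\cH w+O(e^{-(N'+\delta)\rho}).
\end{equation}

\textbf{Step 1.} Let $w=-G\cE(U)$. Then $w\in\cA_+$, $w=O(e^{-N\rho})$ and $\cE(U)+\cH w=-\sum V_jw$. We claim that, for some $c_1>0$,
\begin{equation}\label{lead}
V_jw=\sum_{N\le\lambda<N+c_1}e^{-\lambda\tau_j}V_jw_{j,\lambda}+O(e^{-(N+c)\rho}),
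\end{equation}
and that the coefficients of these $w_{j,\lambda}$ are $O(e^{|\xi|})$.

Take a representation of $w$ of very high order. Consider a sector adjacent to the line $\xi_j=0$, and the edge $\tau_j=C|\xi_j|$ of $\Gamma_j$ which lies in it. On a generic nearby ray, the core terms are negligible and the sector terms have distinct rates. Since $w=O(e^{-N\rho})$, each form $k=\lambda\tau_j+\mu|\xi_j|$ of this sector satisfies $k\ge N\tau_j$ on that edge. In other words $\mu\ge-C(\lambda-N)$. Choose $c_1$ with $Cc_1\le\frac12$.

If $\lambda<N+c_1$, then $\mu\ge-\frac12$, which gives the bound on $w_{j,\lambda}$. Also $w_{j,\lambda}=0$ for $\lambda<N$. If $\lambda\ge N+c_1$, then $k+|\xi_j|\ge(N+c)\tau_j$ on the line and on the edge, hence between them. This proves \eqref{lead} on $\Gamma_j$. Outside $\Gamma_j$, all the terms of \eqref{lead} are $O(e^{-(N+c)\rho})$ by \eqref{gain}.

\textbf{Step 2.} We solve $(\partial_{\tau_j}^2+\cL_j)z_j=f_j$, where $f_j$ is the sum in \eqref{lead}. Along the negative eigenfunction this is a scalar ODE. On its orthogonal complement we invert $\cL_j+\lambda^2$ and use descending induction on the power of $\tau_j$. By Lemma \ref{ode}(i), we obtain a finite sum $z_j$ of terms $\tau_j^ne^{-\lambda\tau_j}\varphi(\xi_j)$, with $\lambda\ge N$ and $\varphi$ bounded and tame. Thus $z_j\in\cA_+$, and $V_iz_j=O(e^{-(N+c)\rho})$ for $i\ne j$. By \eqref{taylor}, $U'=U+w+\sum z_j$ satisfies $\cE(U')=O(e^{-(N+c)\rho})$.

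\textbf{Step 3.} The function $r=u-U'$ is $O(e^{-N'\rho})$ for all $N'<N$. By \eqref{taylor}, $\cH r=O(e^{-(N+c)\rho})$. Apply Lemma \ref{linear} with $N'$ close to $N$, and set $U''=U'+\sum\alpha_jY_j$. If $\alpha_j\ne0$, then $\nu\ge N'$, so $\cH Y_j=O(e^{-(N+c)\rho})$ by \eqref{gain}. Finally $\cE(U'')\in\cA_+$ by Lemma \ref{algebra}. So $U''$ satisfies \eqref{induct} with $N+c$.
\end{proof}

\subsection{Frequencies and modes}
We apply \eqref{site} to $u$. Then $u_{j,0}=Q_j$. With the polynomials $P_{j,k}$ of $u$, set
\[
\Lambda_j=\{\lambda>0:u_{j,\lambda}\ne0\},\qquad E_j=\{k:P_{j,k}\ne0\}.
\]
The sets $\Lambda_j$ have finitely many elements in each bounded interval. The expansions at consecutive solitons share the polynomials $P_{j,k}$, and
\begin{equation}\label{match}
k\in E_{j-1}\cup E_j\ \Longrightarrow\ \lambda_j(k)\in\Lambda_j\cup\{0\}.
\end{equation}
Testing \eqref{nlkg} against translates of a test function, we see that the expansion solves the equation term by term:
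\begin{equation}\label{eq}
\big((\partial_\tau-\lambda)^2+\cL_j\big)u_{j,\lambda}=n_{j,\lambda}:=\sum_{m=2}^p\binom pmQ_j^{p-m}\sum_{\substack{\lambda_1+\dots+\lambda_m=\lambda\\ \lambda_i\in\Lambda_j}}u_{j,\lambda_1}\cdots u_{j,\lambda_m}.
\end{equation}
Comparing representations along generic rays shows also that $u\sim\sum_{k\in E_j}P_{j,k}e^{-k}$ on closed subcones of the interior of $S_j$. This series too solves \eqref{nlkg} formally.

A \emph{mode} is a form $k$ such that $(\Box+1)e^{-k}=0$. It is either \emph{decreasing}, $k=\xi_\alpha$, or \emph{increasing}, $k=-\xi_\beta$. The names refer to $e^{-k}$ as a function of $x$. By \eqref{frame}, the frequencies at $j$ are $\sinh(\theta_j-\alpha)$ and $\sinh(\beta-\theta_j)$. So there are two modes of frequency $\lambda$ at $j$, namely $\lambda\tau_j\pm\kappa\xi_j$ with $\kappa=\sqrt{1+\lambda^2}$.

A mode is \emph{present on the left} of $j$ if it belongs to $E_{j-1}$, and \emph{present on the right} if it belongs to $E_j$. Since $k\ge0$ on its sector, $E_0$ has no decreasing mode and $E_K$ has no increasing mode. The tails of $Q_j$ give $-\xi_j\in E_{j-1}$ and $\xi_j\in E_j$. Hence
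\begin{equation}\label{tails}
\sinh(\theta_{j+1}-\theta_j)\in\Lambda_j\cap\Lambda_{j+1}.
\end{equation}
Call $\lambda\in\Lambda_j$ \emph{indecomposable} if it is not a sum of two or more elements of $\Lambda_j$. Every element of $\Lambda_j$ is a sum of indecomposable ones. By the \emph{leading coefficient} of $u_{j,\lambda}$ or $n_{j,\lambda}$ we mean that of the highest power of $\tau$, translated so that $x_j=0$.

\begin{lemma}\label{atom}
Let $\lambda\in\Lambda_j$ be indecomposable.
\begin{enumerate}
\item The leading coefficient of $u_{j,\lambda}$ solves \eqref{hom}. A mode of frequency $\lambda$ is present on each side of $j$.
\item If $\lambda\ne\nu$, the decreasing mode is present on the left or the increasing mode is present on the right. Consequently, for some $i=j\pm1$ and some $\lambda'\in\Lambda_i\cup\{0\}$,
\[
\lambda=\sinh\big(|\theta_j-\theta_i|+\arsinh\lambda'\big).
\]
\end{enumerate}
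\end{lemma}

\begin{proof}
We have $n_{j,\lambda}=0$, which gives (i). If $\lambda\ne\nu$, the leading coefficient is not in $L^2$, so it grows at one end. The last formula follows from \eqref{match}.
\end{proof}

\section{The Constraint from Negative Times}\label{s:past}
Let $\theta^-_{\min}$ and $\theta^-_{\max}$ be the extreme rapidities of $u$ at $-\infty$.

\begin{proposition}\label{past}
If $\xi_\alpha\in E_K$, then $\alpha\ge\theta^-_{\min}$. If $-\xi_\beta\in E_0$, then $\beta\le\theta^-_{\max}$. In particular, $E_0$ and $E_K$ contain finitely many modes.
\end{proposition}

The proof uses the division argument of Malgrange and Ehrenpreis, see \cite[Section 7.3]{H}. For a complex linear form $\zeta$, write $\hat h(\zeta)=\int e^\zeta h\,dX$.

\begin{lemma}\label{division}
Let $B\ni0$ be an open convex set of real linear forms. Let $e^{\delta|X|}w\in L^2(\R^2)$ and $h=(\Box+1)w$. Assume that $h=g_0+\partial_tg_1+\partial_xg_2$, with $e^kg_i\in L^2$ for all $k\in B$. Then $e^kw\in L^2$ for all $k\in B$, and $\hat h(\xi_\theta)=0$ for all $\theta\in\mathbb C$ such that $\operatorname{Re}\xi_\theta\in B$.
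\end{lemma}

\begin{proof}
The function $\hat h$ is holomorphic on the tube $\{\operatorname{Re}\zeta\in B\}$. For small $\operatorname{Re}\zeta$ it equals $D\hat w$, where $D=\zeta_t^2-\zeta_x^2+1$. The zeros of $D$ are simple, and they are the forms $\xi_\theta$, $\theta\in\mathbb C$. We have
\[
\operatorname{Re}\xi_{\alpha+i\beta}=\cos\beta\;\xi_\alpha.
\]
By varying $\beta$, any zero in the tube is joined, inside the tube, to a zero with $\operatorname{Re}\zeta=0$. By analytic continuation, $\hat h$ vanishes at all of them. So $F=\hat h/D$ is a holomorphic extension of $\hat w$ to the tube.

If $f$ is holomorphic near $\{|z|\le\eta\}$ and $q$ is a quadratic polynomial, then
\[
|f(0)|\max_{|z|=\eta}|q|\le C_\eta\int_{|z|=\eta}|fq|\,|dz|.
\]
To see this, reflect the roots of $q$ out of the disc and use the mean value inequality. We apply it in both coordinate directions. This bounds $(1+|\zeta|)|F(\zeta)|$ by averages of $|\hat h|$ on two small circles around $\zeta$. Hence $F(k+i\,\cdot)\in L^2$, locally uniformly in $k\in B$, and the Paley-Wiener theorem gives the result.
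\end{proof}

\begin{proof}[Proof of Proposition \ref{past}]
By the symmetry $x\mapsto-x$, it suffices to treat $E_K$. Suppose the claim is false, and let $\alpha$ be the largest number below $\theta^-_{\min}$ such that $\xi_\alpha\in E_K$. Choose $\phi_-\in(\alpha,\theta^-_{\min})$ and $\phi_+>\max(\theta_K,\theta^-_{\min})$. Set
\[
\Omega=\{\xi_{\phi_+}\ge0,\ \xi_{\phi_-}\ge0\}.
\]
This is a proper convex cone. Its future edge lies in the interior of $S_K$, and $\xi_\alpha\le0$ on its past edge.

\textbf{Step 1.} We claim that $u=O(e^{-\delta|X|})$ in $\Omega$. Where $|x|\le|t|$, this is Proposition \ref{rate} in both time directions, since $\Omega$ avoids the directions of all the solitons. Next, for $L$ large and $0\le t\le L/2$, let
\[
I(t)=\int_{x\ge L-t}(u^2+u_x^2+u_t^2)\,dx.
\]
The supremum of $|u|$ on this region tends to $0$ as $L\to\infty$, so $I'\ge-o(1)I$. Moreover $I(L/2)\lesssim e^{-\delta L}$ by Proposition \ref{rate}. Hence $I(t)\lesssim e^{-\delta L/2}$. Taking $L=x+t$ proves the claim for $x\ge t\ge0$. Negative times are treated in the same way.

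\textbf{Step 2.} We remove the modes above $\alpha$. Write $P_k=P_{K,k}$, so that
\begin{equation}\label{formal}
(\Box+1)(P_ke^{-k})=\sum_{k_1+\dots+k_p=k}P_{k_1}\cdots P_{k_p}e^{-k}.
\end{equation}
If $k$ is not a mode, this determines $P_k$ from the right side. By induction, every $k\in E_K$ is a sum of modes of $E_K$. These are decreasing, and a sum of two or more decreasing modes is never a mode. Therefore $P_ke^{-k}$ is a free solution when $k$ is a mode, and these free solutions determine the whole series.

Consider the formal solution of \eqref{formal} obtained by keeping only the modes $\xi_{\alpha'}\in E_K$ with $\alpha'>\alpha$. They are finite in number. Each one is at least $c|X|$ on $\Omega$, because $\phi_-<\alpha'<\phi_+$. So, given $N$, a long truncation $Z$ of this series satisfies, in $\Omega$,
\[
Z=O(e^{-\delta|X|}),\qquad (\Box+1)Z-Z^p=O(e^{-N|X|}).
\]
The two series differ only at sums of modes involving some $\xi_{\alpha'}$ with $\alpha'\le\alpha$. Thus, in a conic neighbourhood of the future edge of $\Omega$,
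\begin{equation}\label{diff}
u-Z=d+O(e^{-\xi_\alpha-\delta|X|}),\qquad d=P_{\xi_\alpha}e^{-\xi_\alpha}\ne0.
\end{equation}

\textbf{Step 3.} Let $\chi_0$ be smooth, equal to $0$ on $\R_-$ and to $1$ on $[1,\infty)$. Set $\chi=\chi_0(\xi_{\phi_+})\chi_0(\xi_{\phi_-})$ and $w=\chi(u-Z)$, with $N$ large. Then
\[
h=(\Box+1)w=O(e^{-\delta|X|})\,w+O(e^{-N|X|})+[\Box,\chi](u-Z).
\]
The commutator is supported in two strips along the edges of $\Omega$. It has the form $g_0+\partial_tg_1+\partial_xg_2$ with $|g_i|\lesssim|u-Z|$. For $0\le s<1$, the function $e^{s\xi_\alpha}(u-Z)$ decays exponentially in both strips, by Step 1 and \eqref{diff}.

Suppose that $e^{s\xi_\alpha}w\in L^2$, which is true for $s=0$. If $s\le s'<\min(s+c,1)$, Lemma \ref{division} applies to a neighbourhood $B$ of the segment $[0,s'\xi_\alpha]$. By iteration, $e^{s\xi_\alpha}w\in L^2$ for all $s\in[0,1)$, and
\begin{equation}\label{zero}
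\hat h(\xi_{\alpha+i\beta})=0\quad\text{for }0<\beta<\pi/2.
\end{equation}

\textbf{Step 4.} Write $(\tau,\xi)=(\tau_{\phi_+},\xi_{\phi_+})$ and $\xi_\alpha=\lambda\tau+\kappa\xi$, where $\lambda>0$. Let $h_0=\one_{\tau\ge1}[\Box,\chi_0(\xi)]d$. By Step 3 and \eqref{diff}, the transform of $h-h_0$ is holomorphic near $\xi_\alpha$. Since $d$ is a free solution, its term of highest degree in $\tau$ is $d_0\tau^ne^{-\lambda\tau-\kappa\xi}$, with a constant $d_0\ne0$. Moreover
\[
\int e^{\kappa\xi}\,[-\partial_\xi^2,\chi_0]e^{-\kappa\xi}\,d\xi=2\kappa.
\]
Let $\lambda'=\sinh(\phi_+-\alpha-i\beta)$, so that $\operatorname{Re}\lambda'=\lambda\cos\beta<\lambda$. As $\beta\to0^+$,
\[
\hat h_0(\xi_{\alpha+i\beta})\sim2\kappa\,d_0\,n!\,(\lambda-\lambda')^{-n-1}.
\]
This is unbounded, which contradicts \eqref{zero}.
\end{proof}

\section{Collisions of Many Solitons}\label{s:many}

\subsection{Heights}
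Let $|\cdot|_*$ be a non-archimedean absolute value on the field $\R$. We use the classical fact that such an absolute value on a subfield always extends to $\R$. Define the \emph{height} of a frequency by
\[
h(\lambda)=\max(1,|2\lambda|_*),\qquad\text{so that}\quad h(\lambda+\lambda')\le\max(h(\lambda),h(\lambda')).
\]
For a mode $k=\lambda\tau_j+\mu\xi_j$, set $A_j=\lambda+\mu$ and $B_j=\lambda-\mu$. Then $A_jB_j=-1$. Since $\tau_j\pm\xi_j=e^{\mp\theta_j}(t\pm x)$, we have
\begin{equation}\label{doppler}
h(\lambda_j(k))=\max(|A_j|_*,|B_j|_*),\quad A_i=e^{\theta_i-\theta_j}A_j,\quad B_i=e^{\theta_j-\theta_i}B_j.
\end{equation}
The two modes of frequency $\lambda$ at $j$ are exchanged by swapping $A_j$ and $B_j$. If $h(\lambda)>1$, then $|2\kappa|_*=|A_j-B_j|_*>1$, so $2\kappa\notin\Z$.

\begin{lemma}\label{bounded}
The number $h^*=\sup\{h(\lambda):\lambda\in\Lambda_1\cup\dots\cup\Lambda_K\}$ is finite.
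\end{lemma}

\begin{proof}
By Lemma \ref{atom}(i), every element of $\Lambda_j$ is a sum of frequencies at $j$ of modes of $E_j$. So it suffices to bound the heights of these frequencies. For $j=K$ there are finitely many, by Proposition \ref{past}. For $j<K$, by \eqref{match} and \eqref{doppler}, their heights are at most $C\sup h(\Lambda_{j+1})$. We conclude by descending induction.
\end{proof}

Assume now that the numbers $|e^{\theta_j}|_*$ are not all equal. A \emph{block} is a maximal interval of indices on which they are constant. Let $q>1$ be the smallest ratio, larger to smaller, between the values on two adjacent blocks. By \eqref{tails}, $h^*\ge q$. Call a frequency \emph{high} if its height exceeds $h^*/q$.

Choose a block in which a high frequency exists. Among all $j$ in this block and all high $\lambda\in\Lambda_j$, fix a pair $(j,\lambda)$ with $\lambda$ minimal.

\begin{lemma}\label{onemode}
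The frequency $\lambda$ is indecomposable, and on each side of $j$ only one mode of frequency $\lambda$ is present.
\end{lemma}

\begin{proof}
A decomposition of $\lambda$ would contain a smaller high frequency. Consider the left side, the right side being symmetric. If $j=1$, no decreasing mode is present. If $j-1$ lies in the block, the decreasing mode would have at $j-1$ the same height and a smaller frequency. By \eqref{match} and minimality, it is absent. If $j-1$ lies in another block, then by \eqref{doppler} one of the two modes has height at least $qh(\lambda)>h^*$ at $j-1$. So this mode is absent.
\end{proof}

\subsection{Proof of Theorem \ref{many}(i)}
Let $p\ge5$, and suppose that $z=e^{\theta_i-\theta_l}$ is not an algebraic unit for some $i,l$. Then $|z|_*\ne1$ for some non-archimedean absolute value. Indeed, we use a prime ideal of the number field $\mathbb Q(z)$ if $z$ is algebraic, and the degree on $\mathbb Q(z)$ if $z$ is transcendental.

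Let $(j,\lambda)$ be as above. The leading coefficient of $u_{j,\lambda}$ is a nonzero solution of \eqref{hom}, and $2\kappa\notin\Z$. By Lemma \ref{ode}(ii), both modes are present on one side of $j$. This contradicts Lemma \ref{onemode}.\qed

\subsection{Proof of Theorem \ref{many}(ii)}
For $p=3$ the operator $\cL$ is reflectionless, and a quadratic interaction takes the place of the reflection. Suppose that $z=e^{\theta_{m+1}-\theta_m}$ is transcendental over the field $\mathbb K$ generated by the numbers $e^{\theta_{i+1}-\theta_i}$, $i\ne m$.

\textbf{Step 1.} Choice of the absolute value. Let $\mathcal N$ be the ring of real analytic functions of $s\in(1,\infty)$ which are algebraic over $\mathbb K(s)$. Evaluation at $z$ is injective on $\mathcal N$, because the constant term of a minimal polynomial cannot vanish at $z$. Each nonzero $f\in\mathcal N$ satisfies $f\sim Cs^{\deg f}$ at infinity, with $C\ne0$. Put $|f(z)|_*=2^{\deg f}$, and extend this absolute value to $\R$. The blocks are $\{1,\dots,m\}$ and $\{m+1,\dots,K\}$, and $q=2$.

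Every element of $\bigcup\Lambda_i$ is the value at $z$ of a \emph{positive} function of $\mathcal N$. This follows from Lemma \ref{atom}(ii) by induction along this discrete set, since positive functions of $\mathcal N$ are stable under sums, products and square roots. There is no cancellation in a sum of positive functions. Therefore a decreasing mode of frequency in $\Lambda_i$ has height $|A_i|_*$, and an increasing one has height $|B_i|_*$.

\textbf{Step 2.} Absent modes. Let $(j,\lambda)$ be the minimal pair. Since $\lambda\ne\nu$, Lemma \ref{atom}(ii) applies. The two cases are mirror images, so we assume that the decreasing mode is present on the left. By the proof of Lemma \ref{onemode}, $j=m+1$. Let $\lambda_0=\min\Lambda_j$ and $\lambda_3=\lambda+\lambda_0$, which is high.

We claim that the increasing modes of frequencies $\lambda$ and $\lambda_3$ are absent on both sides of $j$. On the left, they would have height greater than $h^*$ at $m$. On the right, the claim is clear if $j=K$. Otherwise, \eqref{tails} gives $\lambda_0\le\sinh(\theta_{j+1}-\theta_j)$, so
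\[
\arsinh\lambda_3<\arsinh\lambda+\theta_{j+1}-\theta_j.
\]
These modes would then have at $j+1$ a high frequency smaller than $\lambda$, which is impossible.

Let $\kappa=\sqrt{1+\lambda^2}$ and $\kappa_3=\sqrt{1+\lambda_3^2}$. By the claim, the leading coefficient of $u_{j,\lambda}$ is a multiple of $\psi_\kappa$. That of $u_{j,\lambda_0}$ solves \eqref{hom}. If it grew at both ends, \eqref{match} and \eqref{tails} would give $\theta_j-\theta_{j-1}=\theta_{j+1}-\theta_j$, contrary to the choice of $z$. So it is a multiple of $\psi_{\kappa_0}$, where $\kappa_0=\pm\sqrt{1+\lambda_0^2}$, and $\kappa_0=\kappa$ if $\lambda_0=\lambda$.

Any decomposition of $\lambda_3$ contains a high frequency, so $\lambda+\lambda_0$ is the only one. Hence the leading coefficient of $n_{j,\lambda_3}$ is a nonzero multiple of $\psi_\kappa\psi_{\kappa_0}\sech\xi$. Moreover $\kappa_3$ and $\omega=\kappa+\kappa_0+\kappa_3$ have absolute value $h(\lambda)>1$, so they are not integers.

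\textbf{Step 3.} Conclusion. Suppose that $u_{j,\lambda_3}$ has higher degree in $\tau$ than $n_{j,\lambda_3}$. Then its leading coefficient solves \eqref{hom}, and by Step 2 it is a multiple of $\psi_{\kappa_3}$. We lower the degree by subtracting a multiple of a derivative of $e^{-(s-\lambda_3)\tau}\psi_{\sqrt{1+s^2}}$ with respect to $s$ at $s=\lambda_3$. This preserves \eqref{eq}, and only introduces exponentials $e^{\mu\xi}$ with $\mu\in-\kappa_3+2\Z$. After finitely many steps we obtain a tame solution of
\[
(\cL+\lambda_3^2)w=\psi_\kappa\psi_{\kappa_0}\sech\xi
\]
in which $e^{\kappa_3\xi}$ occurs at neither end.

At one end, consider the terms $e^{\mu\xi}$ of $w$ with $\mu\in\kappa_3+2\Z$. Since $\omega\notin\Z$, the source has no such term, so they form a formal homogeneous solution. Its dominant exponent would be $\pm\kappa_3$. But $\kappa_3$ does not occur and $-\kappa_3$ is not in this class, so there is no such term. Therefore the Wronskian $w\psi_{\kappa_3}'-w'\psi_{\kappa_3}$ has no constant term at either end.

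The derivative of this Wronskian is $\psi_\kappa\psi_{\kappa_0}\psi_{\kappa_3}\sech\xi$. By \eqref{vertex} and \eqref{sech}, its two constant terms differ by
\[
\frac{\pi(\lambda\lambda_0\lambda_3)^2}{\cos(\pi\omega/2)}\ne0.
\]
This is a contradiction.\qed

\section{Collisions of Two Solitons}\label{s:two}

\subsection{Quadratic interactions}
For $\lambda_1,\lambda_2>0$, let $\lambda_3=\lambda_1+\lambda_2$, $\kappa_i=\sqrt{1+\lambda_i^2}$ and
\[
J^\pm(\lambda_1,\lambda_2)=\int Q^{p-2}(\xi)\,\varphi_{\lambda_1}(\xi)\,\varphi_{\lambda_2}(\xi)\,\varphi_{\lambda_3}(\pm\xi)\,d\xi.
\]
Since $0<\kappa_1+\kappa_2-\kappa_3<1$, the integral $J^-$ always converges. The integral $J^+$ converges if $\kappa_1+\kappa_2+\kappa_3<p-2$.

\begin{lemma}\label{emit}
Suppose that the leading coefficient of $n_{j,\lambda_3}$ is a nonzero multiple of $Q^{p-2}\varphi_{\lambda_1}\varphi_{\lambda_2}$, and that no mode of frequency $\lambda_3$ is present on the right of $j$.
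\begin{enumerate}
\item If the decreasing mode is absent on the left, then $J^-(\lambda_1,\lambda_2)=0$.
\item If both modes are absent on the left and $\kappa_1+\kappa_2+\kappa_3<p-2$, then $J^+(\lambda_1,\lambda_2)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The leading coefficient $w$ of $u_{j,\lambda_3}$ contains no mode on the right, so it does not solve \eqref{hom}. By \eqref{eq}, up to a factor, $(\cL+\lambda_3^2)w=Q^{p-2}\varphi_{\lambda_1}\varphi_{\lambda_2}$. At each end, the dominant exponential of $w$ is either that of the source or a mode which is present. In both cases of the lemma, the boundary terms therefore vanish when we integrate against $\varphi_{\lambda_3}(\mp\xi)$.
\end{proof}

\begin{lemma}\label{sign}
Let $p\ge5$, let $\ell$ be an integer with $3\le\ell\le\frac{p+1}2$, and let $\lambda^2=\frac14\ell^2-1$. If $\ell\le\frac{p-3}2$, then $J^+(\lambda,\lambda)\ne0$. Otherwise $J^-(\lambda,\lambda)\ne0$.
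\end{lemma}

\begin{proof}
In the first case $\kappa_1+\kappa_2+\kappa_3<2\ell<p-2$, so $J^+$ converges.

\textbf{Step 1.} An identity. Let $y=\xi/a$, $S=\sech y$, $T=\tanh y$, $q=1+2a$ and $z_i=a^2\lambda_i^2$. By the Darboux transformation, if
\[
h_i''-2aTh_i'=z_ih_i,
\]
then $S^a(qTh_i-h_i')$ solves \eqref{PT} with parameter $m_i=\sqrt{a^2+z_i}$. We take $h_1=h_2$ decaying at $+\infty$, and $h_3$ decaying at $\pm\infty$ in the case of $J^\pm$. By the maximum principle we may take them positive, and they are monotone. The functions $r_i=-h_i'/h_i$ satisfy
\begin{equation}\label{ricc}
r_i'=r_i^2+2aTr_i-z_i,\qquad m_i-a\le|r_i|\le m_i+a.
\end{equation}
Indeed, $r_1>0$ tends to $m_1-a$ at $+\infty$, while $r_1'<0$ when $r_1<m_1-a$, and $r_1'>0$ when $r_1>m_1+a$. The other cases follow in the same way or by reflection.

Write $\langle f\rangle=\int fS^{2+2a}h_1h_2h_3\,dy$. Then $J^\pm$ is a nonzero multiple of
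\[
I=\Big\langle\prod_i(r_i+qT)\Big\rangle.
\]
Let $e_1,e_2,e_3$ be the elementary symmetric functions of the $r_i$. Let $Z=z_1+z_2+z_3$ and $F=\sum_i(Z-z_i)r_i$. Differentiating the weight multiplied by $1$, $S^2$, $e_2$ and $Te_1$ gives
\begin{gather*}
(2+2a)\langle T\rangle=-\langle e_1\rangle,\qquad (4+2a)\langle S^2T\rangle=-\langle S^2e_1\rangle,\\
(2-2a)\langle Te_2\rangle=-\langle F+3e_3\rangle,\qquad 3\langle S^2e_1\rangle=2\langle e_1\rangle+Z\langle T\rangle+2\langle Te_2\rangle.
\end{gather*}
We expand $I$, use $T^2=1-S^2$, and eliminate all the terms containing $S$ or $T$:
\[
(4+2a)I=\Big\langle(1-4a)e_3-qF+\frac{q^2(Z-2a)}{2+2a}e_1\Big\rangle.
\]
Now write $r=r_1$, $m=m_1=a\ell/2$ and $z=z_1=m^2-a^2$, so that $z_3=4z$ and $m_3<2m$. Set $w=q/(1+a)\in(1,\frac43]$ and $b=qw\ge1+3a$. The identity becomes $(4+2a)I=\langle B\rangle$, where
\[
B=\alpha r_3-\beta r,\quad \alpha=(1-4a)r^2+(1+4a)wz-ab,\quad \beta=(4-2a)wz+2ab.
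\]
We show that $\langle B\rangle<0$. By \eqref{ricc}, $r^2+z\le2mr$ and $|r_3|\le2m+a$.

\textbf{Step 2.} The case $\ell\le\frac{p-3}2$. Here $r_3>0$ and $2m+a\le1$. We rewrite
\[
B=\big[(r^2+z)r_3-4zr\big]+a\big[((2+3w)z-b)r_3-2br-4r^2r_3-(8-6w)zr\big].
\]
The first bracket is at most $r(2m(2m+a)-4z)=ar(2m+4a)\le ar(1+3a)$. Since $b\ge4z$ and $z\le r(m+a)$,
\[
((2+3w)z-b)r_3\le2zr_3\le2r(m+a)\le(1+a)r.
\]
Therefore $B\le ar(2+4a-2b)<0$.

\textbf{Step 3.} The case $\ell\ge\frac{p-1}2$. Here $r_3<0$ and $m\ge\frac12$. If $p\ge9$, then $a\le\frac14$ and
\[
\alpha\ge(1+4a)w\big(\tfrac14-a^2\big)-ab=\tfrac14b(1+2a)(1-4a)\ge0,
\]
so $B<0$. Three pairs $(p,\ell)$ remain.

For $(5,3)$, we have $-\alpha=r^2+\frac1{12}\le\frac32r$, $|r_3|\le2$ and $\beta=\frac{47}{12}$. So $B<0$.

For $(7,4)$, we have $-\alpha\le\frac13r^2\le\frac13r$, $|r_3|\le\frac53$ and $\beta>1$. So $B<0$.

For $(7,3)$, we have $a=\frac13$, $z=\frac5{36}$, $r\ge\frac16$ and $|r_3|\le\frac13(1+\sqrt6)<\frac76$. Also $-\alpha=\frac13r^2+\frac{125}{432}\le\frac13r+\frac{35}{144}$ and $\beta=\frac{425}{216}$. Hence
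\[
B\le\tfrac{245}{864}-\tfrac{341}{216}\,r.
\]
Differentiating the weight multiplied by $r-\frac18$ gives
\[
0=\Big\langle-2T\big(r-\tfrac16\big)-\tfrac5{36}+r\big(\tfrac14-r\big)+\big(r-\tfrac18\big)|r_3|\Big\rangle\le\Big\langle\tfrac{19}6\big(r-\tfrac16\big)-\tfrac1{14}\Big\rangle.
\]
So $\langle r\rangle/\langle1\rangle>\frac16+\frac1{50}>\frac{245}{1364}$, and $\langle B\rangle<0$.
\end{proof}

\subsection{Proof of Theorem \ref{two}}
Let $K=2$, $\theta=\theta_2-\theta_1$, $\lambda=\sinh\theta$ and $\gamma=\cosh\theta$. By conservation of energy and momentum, the incoming rapidities satisfy
\begin{equation}\label{cons}
\sum_ie^{\pm\theta_i^-}=e^{\pm\theta_1}+e^{\pm\theta_2}.
\end{equation}
Comparing energies in the frame of rapidity $\frac12(\theta_1+\theta_2)$, we see that $\theta^-_{\min}\ge\theta_1$ or $\theta^-_{\max}\le\theta_2$. Changing $x$ to $-x$ if necessary, we assume $\theta^-_{\min}\ge\theta_1$. By \eqref{cons}, we also have $\theta^-_{\max}<\theta_2+\log2$. We record three facts.
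\begin{itemize}
\item[(a)] We have $\lambda\in\Lambda_1\cap\Lambda_2$, and $\nu$ is the only possible indecomposable frequency below $\lambda$. This follows from \eqref{tails} and Lemma \ref{atom}(ii).
\item[(b)] The modes of $E_2$ have frequency at most $\lambda$ at $2$, by Proposition \ref{past}. So every indecomposable $\lambda'\in\Lambda_2$ is at most $\lambda$. Since $E_2$ has no increasing mode, the leading coefficient of $u_{2,\lambda'}$ is a multiple of $\varphi_{\lambda'}$.
\item[(c)] No decreasing mode with frequency in $(\lambda,2\lambda]$ at $2$ belongs to $E_1$. Indeed $\arsinh2\lambda<\theta+\min(\theta,\log2)$. So its frequency at $1$ would lie in $(0,\min(\lambda,\frac34))$, which (a) forbids.
\end{itemize}
By (a), one of the following three cases holds.

\textbf{Case 1:} $\min\Lambda_2=\lambda$. By (b), $\Lambda_2\subset\lambda\N$. Lemma \ref{emit}(i), with (b) and (c), gives $J^-(\lambda,\lambda)=0$. For $p=3$ this contradicts \eqref{vertex} and \eqref{sech}. For $2\lambda\ge\nu$ it contradicts the positivity of $\varphi_{2\lambda}$. So $p\ge5$ and $2\lambda<\nu$.

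The tail of $\varphi_\lambda$ shows that $\xi_1\in E_2$. By Proposition \ref{past}, $\theta^-_{\min}=\theta_1$. By \eqref{cons}, there is exactly one other incoming soliton, and its rapidity is $\theta_2$. So (b) has its analogue at $1$, and $\Lambda_1\subset\lambda\N$.

We claim that $\ell=2\gamma$ is an integer. If not, we apply Lemma \ref{ode}(ii) to the leading coefficient of $u_{1,\lambda}$. Since $E_0$ has no decreasing mode, we obtain $\xi_{\theta_1-\theta}\in E_1$. The frequency of this mode at $2$ is $\sinh2\theta=\ell\lambda$, which contradicts $\Lambda_2\subset\lambda\N$. Now $0<2\lambda<\nu$ gives $3\le\ell\le\frac{p+1}2$, and Lemma \ref{sign} forces $\ell\le\frac{p-3}2$.

The increasing mode of frequency $2\lambda$ at $2$ has frequency $(\ell+\sqrt{\ell^2-3})\lambda\notin\lambda\N$ at $1$. So it is absent from $E_1$. Lemma \ref{emit}(ii) gives $J^+(\lambda,\lambda)=0$, which contradicts Lemma \ref{sign}.

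\textbf{Case 2:} $\min\Lambda_2=\nu<\lambda$ and $\lambda\notin\nu\N$. By (a), $\lambda$ is the smallest element of $\Lambda_2\setminus\nu\N$. So $\lambda$ is indecomposable, and the only decomposition of $\lambda+\nu$ has parts $\lambda$ and $\nu$. Lemma \ref{emit}(i), with (b) and (c), gives $J^-(\lambda,\nu)=0$. This is impossible, since the integrand is positive.

\textbf{Case 3:} $\min\Lambda_2=\nu$ and $\lambda=n\nu$ for an integer $n\ge2$. Then $\Lambda_2\subset\nu\N$ and $\gamma^2=1+n^2\nu^2$, where $\nu^2$ is an integer. Set
\[
\lambda^*=\sinh(\theta+\arsinh\nu)=\tfrac{p+1}2\lambda+\gamma\nu.
\]
The leading coefficient of $u_{2,\nu}$ is a multiple of $Y$, and its left tail gives $\lambda^*\in\Lambda_1$.

Suppose first that $\nu\notin\Lambda_1$. By Proposition \ref{past} and Lemma \ref{atom}(i), the indecomposable elements of $\Lambda_1$ are less than $\sinh(\theta+\log2)<\lambda^*$. By Lemma \ref{atom}(ii), $\lambda$ is the only one. So $\lambda^*\in\lambda\N$, that is, $\gamma\in n\Z$. This contradicts $\gamma^2=1+n^2\nu^2$.

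Suppose finally that $\nu\in\Lambda_1$. Since $E_0$ has no decreasing mode, the leading coefficient of $u_{1,\nu}$ is a multiple of $Y$. Its right tail gives $\lambda^*\in\Lambda_2\subset\nu\N$, so $\gamma$ is an integer. As $1+4\nu^2=(p+1)^2-3$ is not a square, we have $n\ge3$.

Consider the two modes of frequency $2\nu$ at $1$. The increasing one has negative frequency at $2$, because $2\nu<\lambda$. The decreasing one has frequency $2\gamma\nu+\lambda\sqrt{1+4\nu^2}\notin\nu\N$ at $2$. So both are absent on the right of $1$, and the decreasing one is also absent on the left. Lemma \ref{emit}(i) gives $J^-(\nu,\nu)=0$, although the integrand is positive. This last contradiction proves Theorem \ref{two}.\qed

\begin{thebibliography}{99}
\bibitem{A} S. Aryan, \emph{Existence of two-solitary waves with logarithmic distance for the nonlinear Klein-Gordon equation}, Commun. Contemp. Math. 24 (2022).
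\bibitem{CJ} G. Chen and J. Jendrej, \emph{Asymptotic stability and classification of multi-solitons for Klein-Gordon equations}, arXiv:2301.10279.
\bibitem{CoMa} R. C\^ote and Y. Martel, \emph{Multi-travelling waves for the nonlinear Klein-Gordon equation}, Trans. Amer. Math. Soc. 370 (2018).
\bibitem{CM} R. C\^ote and C. Mu\~noz, \emph{Multi-solitons for nonlinear Klein-Gordon equations}, Forum Math. Sigma 2 (2014), e15; arXiv:1210.7953.
\bibitem{F} X. Friederich, \emph{On existence and uniqueness of asymptotic $N$-soliton-like solutions of the nonlinear Klein-Gordon equation}, arXiv:2106.01106.
\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{KHO} A. Koller, Z. Hwang and M. Olshanii, \emph{Emergence of reflectionless scattering from linearizations of integrable PDEs around solitons}, arXiv:1306.0300.
\bibitem{LY} B. Liu and B. Yang, \emph{Nonexistence of pure 2-solitons for the quartic generalized Korteweg-de Vries equation}, arXiv:2612.50125.
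\bibitem{MM1} Y. Martel and F. Merle, \emph{Description of two soliton collision for the quartic gKdV equation}, Ann. of Math. 174 (2011), 757--857.
\bibitem{MM2} Y. Martel and F. Merle, \emph{Inelastic interaction of nearly equal solitons for the quartic gKdV equation}, Invent. Math. 183 (2011), 563--648.
\bibitem{MM3} Y. Martel and F. Merle, \emph{On the nonexistence of pure multi-solitons for the quartic gKdV equation}, Int. Math. Res. Not. (2015), no. 3, 688--739.
\bibitem{MM4} Y. Martel and F. Merle, \emph{Construction of multi-solitons for the energy-critical wave equation in dimension 5}, Arch. Ration. Mech. Anal. 222 (2016).
\bibitem{MM5} Y. Martel and F. Merle, \emph{Inelasticity of soliton collisions for the 5D energy critical wave equation}, Invent. Math. 214 (2018).
\bibitem{Mu} C. Mu\~noz, \emph{On the inelastic two-soliton collision for gKdV equations with general nonlinearity}, Int. Math. Res. Not. (2010).
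\end{thebibliography}
\end{document}
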